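\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\bv}{\mathbf v}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\DeclareMathOperator{\poly}{poly}

\title{A Dichotomy for the Bit Complexity of Sum-of-Squares Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
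\maketitle

\begin{abstract}
A low-degree Sum-of-Squares (SoS) proof may need doubly exponential coefficients. Raghavendra and Weitz showed that this does not happen when the solution set satisfies three conditions: spectral richness, completeness and robustness. We determine exactly which finite constraint languages are free of the problem.

On the positive side, all three conditions can be dropped for local constraints over a finite domain that are preserved by a Taylor operation. For such systems, every inequality with a degree $d$ proof has a degree $O(d)$ proof with coefficients at most $2^{\poly(n^d)}$. There is no additive error, and the system may be unsatisfiable. This covers every language whose constraint satisfaction problem with constants is tractable by the Bulatov--Zhuk theorem. The method also completes the classification of the bounded-degree ideal membership problem.

On the negative side, every other language has instances with constant-degree proofs for which doubly exponential coefficients are unavoidable up to degree $\Omega(n^{1/5})$. The construction gives CNF formulas that have constant-degree refutations but no refutation of bit size below $2^{\Omega(n^{1/5})}$. This answers a question of Hakoniemi for SoS.
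\end{abstract}

\section{Introduction}

The Sum-of-Squares (SoS) proof system certifies that a polynomial $r$ is non-negative on the solutions $S\subseteq\R^n$ of a system of equations $\cP$ and inequalities $\cQ$. Its appeal is that the degree $d$ proofs are the solutions of a semidefinite program of dimension $n^{O(d)}$.

As an example, consider minimizing a cost subject to parity constraints:
\[
\text{minimize } r(x)\quad\text{subject to}\quad x_i^2=1\ \ (i\in[n]),\qquad x_ix_jx_l=b_{ijl}\ \ ((i,j,l)\in E).
\]
An SoS proof of the bound $r\ge\theta$ writes $r-\theta$ as a sum of squares plus multiples of the constraints. To search for one with the ellipsoid method, we need to know that some proof has coefficients of at most exponential size. O'Donnell \cite{OD17} pointed out that low degree does not guarantee this.

Raghavendra and Weitz \cite{RW17} gave the first general guarantee. Their main theorem bounds the coefficients under three conditions. The moment matrix of $S$ has no tiny non-zero eigenvalue (\emph{spectral richness}). Every low-degree polynomial vanishing on $S$ has a low-degree derivation from $\cP$ (\emph{completeness}). The inequalities hold on $S$ with some slack (\emph{robustness}). They left open the case of refutations, where $S$ is empty. They also constructed a Boolean system, with constraints on many variables each, for which the coefficients blow up. Hakoniemi \cite{Hak21} turned that system into a lower bound on the bit size of refutations, and asked about CNF formulas.

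Later work has relaxed the three conditions. Gribling, Polak and Slot \cite{GPS23} removed robustness and allowed a linear functional in place of the average over $S$. Bortolotti, Mastrolilli and Vargas \cite{BMV25} allowed derivations in polynomial calculus, at the price of an additive error. In this way they handled constraints preserved by a semilattice or by the dual discriminator, and refutations for languages of bounded width. Bortolotti and Mastrolilli \cite{BM26} added the median of a chain. Mastrolilli \cite{Mas26} allowed two-sided SoS derivations and treated Min-closed Boolean linear inequalities. Majority-closed ones are treated in \cite{BEM26}.

These applications all show that the identities valid on $S$ have low-degree derivations. That is false for the parity constraints above \cite{Gri01b}. To our knowledge, the coefficient question was open even for a general majority operation on a finite domain, and no system of constraints of bounded arity was known to need large coefficients at every constant degree.

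\subsection{Our Results}

We settle the question for every finite constraint language. The dividing line is the existence of a \emph{Taylor} operation preserving the constraints (Section~\ref{sec:domains}). Semilattice, majority, near-unanimity and Mal'tsev operations are all Taylor. We write $\|r\|$ for the sum of the absolute values of the coefficients of $r$.

\begin{theorem}\label{thm:main}
Fix a finite domain $D\subset\mathbb Q$ and an integer $\kappa$. Let $(\cP,\cQ)$ be a system of equations and inequalities over $D^n$, with integer coefficients bounded by $B$. Suppose that the constraints have arity and degree at most $\kappa$ and are preserved by a common Taylor operation (Definition~\ref{def:taylor}). If $r$ has a degree $d$ SoS proof of non-negativity from $(\cP,\cQ)$, then it has one of degree $O(d)$ with coefficients at most
\[
2^{\poly(n^d,\log B)}\cdot\max(1,\|r\|).
\]
\end{theorem}

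The conclusion is that of \cite{RW17}, for the same polynomial $r$ and from the original axioms. None of their three conditions is assumed, and $r=-1$ is allowed. We prove the theorem through a criterion (Theorem~\ref{thm:criterion}) that also contains their main theorem. The criterion asks for a well-conditioned linear functional, which need not come from actual solutions. The main work is to construct one.

The Taylor hypothesis is best possible, even if an additive error and a much larger degree are allowed.

\begin{theorem}\label{thm:converse}
Let $\Gamma$ be a finite constraint language that no Taylor operation preserves. There are a constant $c>0$, a fixed polynomial $r$, and $n$-variable instances of $\Gamma$ for infinitely many $n$, such that
\begin{itemize}
\item $r$ has an SoS proof of non-negativity of degree $O(1)$;
\item every SoS proof of $r+\frac12\ge0$ of degree at most $cn^{1/5}$ has a coefficient of absolute value at least $2^{2^{cn^{1/5}}}$.
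\end{itemize}
\end{theorem}

The core of this lower bound is a family of CNF formulas. It refutes the hypothesis, discussed in \cite{BMV25}, that CNF formulas have no bit complexity problem.

\begin{theorem}\label{thm:cnf}
There is a constant $c>0$ such that each of the following holds for infinitely many $n$.
\begin{enumerate}
\item Some $n$-variable $3$-CNF has a degree $3$ SoS refutation, while every refutation of degree at most $cn^{1/5}$ has a coefficient of absolute value at least $2^{2^{cn^{1/5}}}$.
\item Some $n$-variable $6$-CNF has a degree $6$ SoS refutation with polynomially many monomials, while every refutation, of any degree, takes $2^{cn^{1/5}}$ bits to write with rational coefficients in binary.
\end{enumerate}
\end{theorem}

Finally, the problem $\mathrm{IMP}_d(\Gamma)$ asks whether a given polynomial of degree at most $d$ vanishes on all solutions of a given instance of $\Gamma$. Motivated by the completeness condition, Mastrolilli \cite{Mas21} studied it on the Boolean domain. Bulatov and Rafiey \cite{BR22a,BR22b} developed the hardness theory and found tractable classes on larger domains. The classification was still incomplete on three elements \cite{BM26}. The tractable half of the next statement is new.

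\begin{corollary}\label{cor:imp}
Let $\Gamma$ be a finite constraint language. If a Taylor operation preserves $\Gamma$, then $\mathrm{IMP}_d(\Gamma)$ is solvable in polynomial time for every $d$. Otherwise it is coNP-complete for all large enough $d$.
\end{corollary}

The positive results rest on one congruence. By a theorem of Barto and Kozik, a Taylor operation yields a cyclic operation $t$ of prime arity $\pi$. Extend $t$ multilinearly to signed measures. Then every integer-valued signed measure $h$ satisfies
\[
t(h,\dots,h)\equiv h\pmod\pi .
\]
From this we derive a quantitative Chinese remainder theorem, which produces the required functional.

\section{Preliminaries}

Throughout, $n\ge2$ and $d\ge1$. We write $\R[x]_d$ for the polynomials of degree at most $d$, and $\bv$ for the vector of monomials of degree at most $d$. The Euclidean norm of the coefficient vector of $f$ is $\|f\|_2$. The following consequence of Cramer's rule is used repeatedly.

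\begin{lemma}\label{lem:cramer}
Let $M$ be an integer matrix of rank at most $N$, with entries bounded by $B\ge1$. Its kernel has a basis of integer vectors with entries at most $(NB)^N$. Every $y$ in its image equals $Mz$ for some $z$ with at most $N$ non-zero entries, each at most $(NB)^N\|y\|_\infty$.
\end{lemma}
\begin{proof}
Apply Cramer's rule to a maximal non-singular submatrix. Its determinant is a non-zero integer, and all minors of $M$ are at most $(NB)^N$ in absolute value.
\end{proof}

In particular, an approximate solution $z$ of $Mz=0$ is within $(NB)^N\|Mz\|_\infty$ of an exact one in each coordinate.

\subsection{Polynomial Proofs}

An \emph{SoS proof} of $r\ge0$ from $(\cP,\cQ)$ is a polynomial identity
\[
r=\sum_{q\in\cQ\cup\{1\}}\sum_j q\,s_{q,j}^2+\sum_{p\in\cP}\lambda_p\,p .
\]
Its \emph{degree} is the largest degree of a summand. It is a \emph{refutation} if $r=-1$, and a \emph{derivation} if there are no squares. Its \emph{magnitude} is $\sum_{q,j}\|s_{q,j}\|_2^2+\sum_p\|\lambda_p\|$.

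Magnitude is subadditive, and it scales linearly when a proof is multiplied by a positive number. A proof of magnitude $T$ has coefficients at most $\max(1,T)$. Diagonalizing the Gram matrices does not change the magnitude, so $n^{O(d)}$ squares for each $q$ suffice in degree $d$.

\subsection{Pseudo-Rich Systems}

Let $e=2d+\max_{q\in\cQ\cup\{1\}}\deg q$. For a linear functional $L$ on $\R[x]_e$ and $q\in\cQ\cup\{1\}$, let $M_q(L)=L(q\,\bv\bv^T)$. We identify a vector $c$ with the polynomial $c^T\bv$.

\begin{definition}\label{def:pseudorich}
The system $(\cP,\cQ)$ is \emph{$(\Delta,k)$-pseudo-rich up to degree $d$}, where $\Delta\ge1$ and $k\ge e$, if there are a linear functional $L$ on $\R[x]_e$ and a subspace $W\subseteq\ker L$ such that:
\begin{enumerate}
\item[(a)] $|L(f)|\le\Delta\|f\|$ for all $f$.
\item[(b)] Each $M_q(L)$ is positive semidefinite, with non-zero eigenvalues at least $1/\Delta$.
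\item[(c)] $W$ contains every $\lambda p$ of degree at most $d$ with $p\in\cP$. It also contains $qsf$ whenever $s\in\ker M_q(L)$ and $f\in\R[x]_d$.
\item[(d)] Every $w\in W$ has an SoS proof of $w\ge0$ of degree at most $k$ and magnitude at most $\Delta\|w\|$.
\end{enumerate}
\end{definition}

The functional is not normalized, and $L=0$ is allowed. The definition combines the functionals of \cite{GPS23} with the two-sided SoS derivations of \cite{BMV25,Mas26}.

\subsection{Finite Domains}\label{sec:domains}

Fix a finite set $D\subset\mathbb Q$ with $|D|\ge2$. A system is \emph{over $D$} if $\cP$ contains the domain polynomials $\prod_{c\in D}(x_i-c)$ for all $i$. By division, a polynomial $f$ of degree $k$ that vanishes on $D^n$ has a degree $k$ derivation from these, of magnitude $2^{O(k)}\|f\|$. We may therefore calculate with functions on $D^n$.

A \emph{partial assignment} of size $|I|$ is an element $a\in D^I$ with $I\subseteq[n]$. Its indicator function is $\one_a$. Let $V_k$ be the span of the indicators of size at most $k$. It contains the polynomials of degree $k$, and its elements are polynomials of degree at most $|D|k$. Let $\Sigma_k\subseteq V_{2k}$ be the cone of sums of squares of elements of $V_k$. This cone is closed, because in an orthonormal basis the trace of a Gram matrix of $f$ is the mean of $f$.

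A \emph{pseudo-distribution of level $k$} is a linear functional $\mu$ on $V_{2k}$ that is non-negative on $\Sigma_k$ and has $\mu(1)=1$. Since $\one_a^2=\one_a$, its marginals on sets of at most $k$ variables are probability distributions. If $f\in V_{2k}\setminus\Sigma_k$, then $\mu(f)<0$ for some such $\mu$. To see this, separate $f$ from $\Sigma_k$, add a little of the uniform distribution, and normalize.

An operation $t:D^j\to D$ \emph{preserves} a relation if the relation is closed under applying $t$ coordinatewise. It is \emph{idempotent} if $t(x,\dots,x)=x$. It is \emph{cyclic} if it is invariant under cyclic shifts of its arguments. It is \emph{Taylor} if it is idempotent and, for each position $i$, it satisfies an identity $t(\cdots)=t(\cdots)$ in two variables $x,y$ that has $x$ in position $i$ on the left and $y$ in position $i$ on the right.

\begin{definition}\label{def:taylor}
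A system over $D$ is a \emph{Taylor system} with parameters $(\kappa,B)$ if its constraints, other than the domain polynomials, can be divided into groups as follows. Each group mentions at most $\kappa$ variables. Its polynomials have degree at most $\kappa$ and integer coefficients bounded by $B$. A single Taylor operation preserves, for each group, the set of assignments to its variables that satisfy it.
\end{definition}

A \emph{constraint language} $\Gamma$ is a finite set of relations on $D$, and an instance applies these relations to tuples of variables. We encode each constraint by the equation $p=0$, where $p$ is the indicator of violation, scaled by a constant to have integer coefficients. Clauses of a CNF are encoded in the same way. We use two known facts.

\begin{fact}[\cite{BK12}]\label{fact:cyclic}
Relations on $D$ that are preserved by a common Taylor operation are preserved by a common idempotent cyclic operation of arity $\pi$, for every prime $\pi>|D|$.
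\end{fact}

\begin{fact}[\cite{Tay77,BJ01,Gei68}; see also \cite{BJK05,BK12}]\label{fact:hard}
If no Taylor operation preserves $\Gamma$, then there are disjoint non-empty sets $D_0,D_1\subseteq D$ with the following property. For every $R\subseteq\{0,1\}^3$, the relation $\bigcup_{z\in R}D_{z_1}\times D_{z_2}\times D_{z_3}$ is defined by an existentially quantified conjunction of relations of $\Gamma$, equalities, and singleton relations $\{c\}$.
\end{fact}

\section{Examples of Pseudo-Rich Systems}

\paragraph{Rich solution spaces.}
In the terminology of \cite{RW17}, the solution set $S$ is $(\delta,k,\epsilon)$-rich if three conditions hold. The average $M_S$ of $\bv\bv^T$ over $S$ has non-zero eigenvalues at least $\delta$. Every element of $\ker M_S$ has a degree $k$ derivation from $\cP$. Every $q\in\cQ$ exceeds $\epsilon$ on $S$. We may assume $\delta,\epsilon\le1$.

\begin{lemma}\label{lem:rich}
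Suppose that $S$ is $(\delta,k,\epsilon)$-rich, that the coefficients of $\cP$ are integers, and that these coefficients and the coordinates of points of $S$ are bounded by $B$. Then the system is $(\Delta,k+e)$-pseudo-rich with $\log\Delta=\poly(n^{k+e},\log B,\log\frac1\delta,\log\frac1\epsilon)$.
\end{lemma}
\begin{proof}
Let $L$ be the average over $S$. Let $W$ consist of the polynomials in $\R[x]_e$ that have a derivation of degree at most $k+e$. Then $W\subseteq\ker L$, and (a) is clear. Each $M_q(L)$ dominates $\epsilon M_S$ and has the same kernel, which gives (b) and (c). Finding a derivation means solving an integer linear system, so Lemma~\ref{lem:cramer} gives (d).
\end{proof}

\paragraph{Taylor systems.}
Our main example needs no assumption on the solutions. We prove it in Section~\ref{sec:taylor}.

\begin{theorem}\label{thm:taylor}
For every $d$, a Taylor system with parameters $(\kappa,B)$ is $(\Delta,O(d))$-pseudo-rich up to degree $d$, with $\Delta=2^{\poly(n^d,\log B)}$. The implied constant and the polynomial depend only on $D$ and $\kappa$.
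\end{theorem}

The theorem applies to constraints of bounded arity of the following kinds, among others:
\begin{itemize}
\item Horn clauses, 2-clauses, or parity constraints;
\item relations preserved by any one majority or near-unanimity operation;
\item relations from any one core language of bounded width;
\item relations preserved by any one Mal'tsev operation, such as cosets in powers of a finite group.
\end{itemize}

\subsection{Limitations}

Theorem~\ref{thm:taylor} concerns bounded arity. Global constraints such as \textsc{Matching} and \textsc{Max-Bisection} enter our criterion only through Lemma~\ref{lem:rich}. We do not recover the results of \cite{Mas26,BEM26} on inequalities of unbounded arity. As in \cite{RW17}, our upper bounds are on the magnitude of real coefficients; see \cite{GPS23,Mas26} for the passage from such bounds to rational approximate proofs. The exponent $1/5$ in our lower bounds is smaller than the exponent $1/2$ that \cite{RW17} obtain with non-local constraints, and we have not tried to optimize it.

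\section{Pseudo-Rich Systems Yield Bounded SoS Proofs}

The proof of the criterion is the projection argument of \cite{RW17}. Together with Lemma~\ref{lem:rich}, it recovers their polynomial bound for rich systems.

\begin{theorem}\label{thm:criterion}
Let $(\cP,\cQ)$ be $(\Delta,k)$-pseudo-rich up to degree $d$. If $r$ has a degree $d$ SoS proof of non-negativity, then it has one of degree at most $k$ and magnitude at most $3\Delta^3H\|r\|$, where $H=\binom{n+d}{d}\max_{q\in\cQ\cup\{1\}}\|q\|$.
\end{theorem}
\begin{proof}
For each term $qs^2$ of the given proof, write $s=s'+s''$ with $s''\in\ker M_q(L)$ and $s'$ orthogonal to this kernel. By (c), the difference $qs^2-qs'^2=qs''(2s'+s'')$ lies in $W$, and so does each term $\lambda_pp$. Hence
\[
r=\sum_{q,j}q\,s_{q,j}'^{\,2}+w\qquad\text{for some }w\in W .
\]
Apply $L$. By (a) and (b), $\sum_{q,j}\|s'_{q,j}\|_2^2\le\Delta L(r)\le\Delta^2\|r\|$. The displayed identity now gives $\|w\|\le(1+H\Delta^2)\|r\|$. Replace $w$ by the proof that (d) provides.
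\end{proof}

Theorem~\ref{thm:main} follows from Theorems~\ref{thm:taylor} and~\ref{thm:criterion}.

\section{Local Systems With No Small-Coefficient Proofs}\label{sec:lower}

The lower bounds all come from the following statement.

\begin{proposition}\label{prop:formula}
For every large $k$ there is a CNF $F_k$ with $\Theta(k^5)$ variables and clauses, each clause on three distinct variables, with two properties. It has a degree $3$ SoS refutation. It also has a level $k$ pseudo-distribution under which each clause is violated with probability at most $2^{-2^{k-1}}$.
\end{proposition}

We start from the repeated squaring of knapsack sums used in \cite{OD17,RW17,Hak21}. Each of its equations says that two sets have the same size, and we make it local by asking for a bijection between the sets. The difficulty is that the pseudo-distribution pretends that these sizes are not integers.

\subsection{Bijections Between Sets of Fractional Size}

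Write $(\tau)_j=\tau(\tau-1)\cdots(\tau-j+1)$. Let $\tau\ge2k$ be real, and let $(a_i)_{i\in I}$ and $(b_j)_{j\in J}$ be Boolean variables with sums $|a|$ and $|b|$. For $M\subseteq I\times J$ with $|M|\le2k$, put
\[
E(M)=\frac1{(\tau)_{|M|}}\prod_{(i,j)\in M}a_ib_j\quad\text{if $M$ is a matching,}\qquad E(M)=0\quad\text{otherwise.}
\]
When $|a|=|b|=\tau$, this is the probability that a random bijection between the supports of $a$ and $b$ contains $M$. Let $G$ be the matrix with entries $E(M\cup M')$, indexed by the sets of size at most $k$.

The next proof uses the partition algebra at a real parameter \cite{HR05,Del07}. Extrapolating from integer parameters is also the idea behind the lower bounds of \cite{Gri01a,Pot19}.

\begin{lemma}\label{lem:bijection}
There is a matrix $H$ with at most $(2|I||J|)^{2k}$ rows and the following properties. Each entry is a monomial of degree at most $4k$ in $a,b$, with a coefficient of absolute value at most $\tau^k$. Each entry of $H^TH-G$ agrees on Boolean points with a polynomial $f_1\cdot(|a|-\tau)+f_2\cdot(|b|-\tau)$ of degree $O(k)$.
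\end{lemma}
\begin{proof}
Consider tuples over $I$ of length between $0$ and $k$. The \emph{pattern} $\alpha$ of a pair of tuples $(\bi,\bi')$ records their two lengths and which of their entries are equal. Let $|\alpha|\le2k$ be the number of distinct entries. Let $E_\alpha(a)$ be the matrix whose $(\bi,\bi')$ entry is the product of the $a_i$ over these distinct entries if the pattern is $\alpha$, and is zero otherwise. On Boolean points,
\begin{equation}\label{eq:structure}
E_\alpha(a)E_\beta(a)=\sum_\gamma c_{\alpha\beta}^\gamma(|a|)\,E_\gamma(a),
\end{equation}
where the $c_{\alpha\beta}^\gamma$ are polynomials of degree at most $k$ that do not depend on $I$. Indeed, once we fix which entries of the middle tuple are new, say $l$ distinct ones, there are $(|a|-|\gamma|)_l$ ways to choose them from the support of $a$.

Let $\cA$ be the real vector space with a basis $(e_\alpha)$ indexed by patterns. Give it the product with structure constants $c_{\alpha\beta}^\gamma(\tau)$. Let $*$ be the involution that exchanges the two tuples of a pattern. Define an inner product by $\langle e_\alpha,e_\beta\rangle=\delta_{\alpha\beta}(\tau)_{|\alpha|}$. It is positive definite, since $(\tau)_{|\alpha|}\ge1$.

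For an integer $\tau\ge2k$ and $|I|=\tau$, the map $e_\alpha\mapsto E_\alpha(1,\dots,1)$ identifies $\cA$ with a matrix algebra, with transposition and the Frobenius inner product. In that case $\cA$ is associative, its unit $1$ is the sum of the $e_\alpha$ over the patterns of pairs $(\bi,\bi)$, and
\[
(xy)^*=y^*x^*,\qquad\langle xy,z\rangle=\langle y,x^*z\rangle,\qquad\langle1,1\rangle=\sum_{l=0}^k\tau^l .
\]
All of these statements are polynomial identities in $\tau$. They therefore hold for every real $\tau\ge2k$.

Let $\hat e_\alpha$ be the normalization of $e_\alpha$, and let $\Omega=\sum_\alpha\hat e_\alpha\otimes\hat e_\alpha\in\cA\otimes\cA$. Then $\Omega^*=\Omega$. Expanding in the orthonormal basis gives $(1\otimes x)\Omega=(x^*\otimes1)\Omega$ for all $x\in\cA$. Therefore
\[
\Omega^2=Z\Omega,\qquad\text{where }Z=\sum_\alpha\hat e_\alpha\hat e_\alpha^*\otimes1 .
\]
Under left multiplication on $\cA\otimes\cA$, the operator $\Omega$ is symmetric and $Z$ is positive semidefinite. If $\Omega y=\lambda y$ with $\lambda\ne0$, then $Zy=\lambda y$. So $\Omega$ has no negative eigenvalue. Consequently, some real polynomial in $\Omega$ is a self-adjoint square root $h=\sum h_{\alpha\beta}\,e_\alpha\otimes e_\beta$ of $\Omega$. By Parseval's identity,
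\[
\sum h_{\alpha\beta}^2\le\langle h,h\rangle=\langle1\otimes1,\Omega\rangle=\sum_\alpha\langle1,\hat e_\alpha\rangle^2=\langle1,1\rangle\le\tau^{2k}.
\]

Put $\widetilde H=\sum h_{\alpha\beta}E_\alpha(a)\otimes E_\beta(b)$. It is symmetric, and exactly one pair of patterns contributes to each entry. By \eqref{eq:structure} and $h^2=\Omega$, the matrix $\widetilde H^2$ agrees on Boolean points with
\[
\widetilde G=\sum_\alpha\frac{E_\alpha(a)\otimes E_\alpha(b)}{(\tau)_{|\alpha|}}
\]
up to multiples of $|a|-\tau$ and $|b|-\tau$ of degree $O(k)$.

Order each set $M$, so that it becomes a pair of tuples $(\bi,\bj)$. The union $M\cup M'$ is a matching exactly when $(\bi,\bi')$ and $(\bj,\bj')$ have the same pattern $\alpha$, and then $|M\cup M'|=|\alpha|$. So $G$ is a principal submatrix of $\widetilde G$. Let $H$ consist of the corresponding columns of $\widetilde H$.
\end{proof}

\subsection{A Hard 3-CNF}

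\begin{proof}[Proof of Proposition~\ref{prop:formula}]
\emph{The formula.} Let $K=Ck$ for a large integer constant $C$. Take $k+1$ blocks of Boolean variables $w$. Block $\ell$ has size $n_\ell=2K$ for $\ell\le k$, and $n_{k+1}=K$. Let $\sigma_\ell$ be the sum of block $\ell$, and let $y_\ell=\sigma_\ell-K$. The equations $y_1=\frac12$ and $y_\ell^2=y_{\ell+1}$ can be written as
\begin{equation}\label{eq:squaring}
2\sigma_1=2K+1,\qquad\qquad\sigma_\ell^2+K^2+K=2K\sigma_\ell+\sigma_{\ell+1}\quad(1\le\ell\le k).
\end{equation}
Number them $0,\dots,k$. Each has the form $\sum_{i\in I}a_i=\sum_{j\in J}b_j$. Here the $a_i$ and $b_j$ are monomials in $w$ of degree at most two, listed with repetition, and $|I|,|J|$ are $\Theta(K^2)$ for $\ell\ge1$ and $\Theta(K)$ for $\ell=0$.

For each of these equations, introduce new Boolean variables $x_{ij},s_{ij},s'_{ij}$ and impose
\begin{equation}\label{eq:gadget}
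s_{ij}=s_{i,j-1}+x_{ij},\qquad s_{i,|J|}=a_i,\qquad s'_{ij}=s'_{i-1,j}+x_{ij},\qquad s'_{|I|,j}=b_j,
\end{equation}
where $s_{i0}=s'_{0j}=0$. Also impose the \emph{unit equations}, which say that each variable of the last block equals $1$.

Every imposed equation mentions at most three variables. For each, choose three distinct variables that include these, all from the last block in the case of a unit equation. Put into $F_k$ the clauses that exclude the violating assignments to the three variables. There are $\Theta(kK^4)=\Theta(k^5)$ variables and clauses.

\medskip\noindent\emph{The refutation.} Modulo the Boolean axioms, each imposed equation is a linear combination of its clauses. Summing \eqref{eq:gadget} derives \eqref{eq:squaring}, and summing the unit equations derives $y_{k+1}=0$. Put $\eta_\ell=2^{-2^{\ell-1}}$ and $\eta=\eta_{k+1}=2^{-2^k}$. Modulo the derived equations,
\[
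y_1-\eta_1\equiv0,\qquad y_{\ell+1}-\eta_{\ell+1}\equiv(y_\ell-\eta_\ell)^2+2\eta_\ell(y_\ell-\eta_\ell).
\]
By induction, $-\eta\equiv y_{k+1}-\eta$ is congruent to a sum of squares of linear polynomials. Dividing by $\eta$ gives a refutation of degree $3$.

\medskip\noindent\emph{A functional on the blocks.} On functions of block $\ell$, define $\varphi_\ell$ by giving each multilinear monomial of degree $j$ the value $(K+\eta_\ell)_j/(n_\ell)_j$. Let $\varphi$ be the tensor product of the $\varphi_\ell$. The \emph{block degree} of a polynomial is its largest degree in a single block. A direct calculation on monomials shows that
\begin{equation}\label{eq:knapsack}
\varphi\big(f\cdot(y_\ell-\eta_\ell)\big)=0\qquad\text{whenever $f$ has block degree less than $K$.}
\end{equation}

Grigoriev's knapsack theorem \cite{Gri01a} states that, on $2K$ Boolean variables and for $K<\tau<K+1$, the functional with moments $(\tau)_j/(2K)_j$ is non-negative on squares of polynomials of degree less than $K$. This applies to $\varphi_1,\dots,\varphi_k$. Let $\varphi^\circ$ be obtained from $\varphi$ by replacing $\varphi_{k+1}$ with evaluation at the all-ones point. Then $\varphi^\circ$ is non-negative on squares of polynomials of block degree less than $K$.

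In degrees less than $K$, the moments of $\varphi_1,\dots,\varphi_k$ lie in $[0,1]$, and those of $\varphi_{k+1}$ lie in $[1,1+2K\eta]$. So for $f$ of block degree less than $K$,
\begin{equation}\label{eq:close}
|\varphi(f)-\varphi^\circ(f)|\le2K\eta\|f\| .
\end{equation}

\medskip\noindent\emph{Extension to all variables.} Let $\tau_\ell\ge2K$ be the common value of the two sides of equation $\ell$ of \eqref{eq:squaring} when each $y_j$ is set to $\eta_j$. Let $E_\ell,G_\ell,H_\ell$ be the objects of Lemma~\ref{lem:bijection} with parameter $\tau_\ell$, with the monomials of equation $\ell$ substituted for $a$ and $b$.

Define a linear functional $\Lambda$ on polynomials of degree at most $2k$ as follows. First replace $s_{ij}$ and $s'_{ij}$ by the corresponding partial sums of the $x_{ij}$. Then, in each monomial, replace the $x$-variables of equation $\ell$ by $E_\ell(M)$, where $M$ is the set of their indices. Finally apply $\varphi$.

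Each block occurs in at most two equations of \eqref{eq:squaring}. Hence every polynomial in $w$ that appears below has block degree $O(k)$, which is less than $K$ when $C$ is large. By \eqref{eq:knapsack}, $\varphi$ annihilates all the multiples of $|a|-\tau_\ell$ and $|b|-\tau_\ell$ that appear.

The functional $\Lambda$ annihilates multiples of the Boolean axioms. For $s_{ij}$ and $s'_{ij}$, this is because $E_\ell$ vanishes on non-matchings. So $\Lambda$ is a functional on $V_{2k}$, and $\Lambda(1)=1$.

It also annihilates multiples of the equations \eqref{eq:gadget}. The recurrences vanish after the substitution. For the row equations, we compare $\sum_jE_\ell(M\cup\{(i,j)\})$ with $a_iE_\ell(M)$ on Boolean points. They are equal if $M$ covers $i$ or is not a matching. Otherwise the sum is
\[
a_iE_\ell(M)\cdot\frac{|b|-|M|}{\tau_\ell-|M|},
\]
which differs from $a_iE_\ell(M)$ by a multiple of $|b|-\tau_\ell$. Columns are symmetric.

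Each clause polynomial of \eqref{eq:gadget} is a multiple of its equation as a function on the cube, so it has value zero under $\Lambda$. By \eqref{eq:close}, the clauses of the unit equations have value $O(K\eta)$.

\medskip\noindent\emph{Positivity.} Let $g$ be multilinear of degree at most $k$. After substituting for $s$ and $s'$, let $c$ be the vector of its coefficients with respect to the $x$-variables. The entries of $c$ are polynomials in $w$, of total norm at most $2^{\poly(k)}\|g\|$. With $H=\bigotimes_\ell H_\ell$, Lemma~\ref{lem:bijection} and \eqref{eq:knapsack} give
\[
\Lambda(g^2)=\varphi\Big(c^T\Big(\bigotimes_\ell G_\ell\Big)c\Big)=\varphi\big((Hc)^T(Hc)\big).
\]
The last argument is a sum of squares of norm at most $2^{\poly(k)}\|g\|^2$. It is non-negative under $\varphi^\circ$, so \eqref{eq:close} gives $\Lambda(g^2)\ge-2^{\poly(k)}\eta\|g\|^2$.

Let $n=\Theta(k^5)$ be the number of variables. Since $\|g\|\le3^n\max|g|$, the mean of $g^2$ on the cube is at least $18^{-n}\|g\|^2$. Mixing $\Lambda$ with the uniform distribution, taken with a suitable weight $2^{\poly(k)}\eta$, therefore gives a pseudo-distribution of level $k$. Under it, each clause is violated with probability at most $2^{\poly(k)}\eta\le2^{-2^{k-1}}$.
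\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cnf}]
Let $\mu$ be the pseudo-distribution of Proposition~\ref{prop:formula}. Consider a refutation of $F_k$ in which each monomial of each $s_j$ and $\lambda_p$ involves at most $k/2$ variables. For a clause polynomial $p$ and such a monomial $u$, we have $0\le\mu(up)\le\mu(p)$, because the marginals of $\mu$ on $k$ variables are distributions. Applying $\mu$ to the refutation gives
\begin{equation}\label{eq:lower}
1\le2^{-2^{k-1}}\sum_{\text{clauses }p}\|\lambda_p\| .
\end{equation}
The sum involves $2^{\poly(k)}$ coefficients, which proves the first part.

For the second part we use the standard XOR substitution. Replace each variable of $F_k$ by the parity of a new pair of variables, and expand each clause into eight clauses of width six. Substituting into the refutation of $F_k$ gives a refutation of degree $6$ with polynomially many monomials.

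Suppose that the new formula has a refutation written with $b<(4/3)^{k/2}$ bits. In each pair, set a random variable to a random value. A monomial that meets more than $k/2$ pairs survives with probability at most $(3/4)^{k/2}$. So some restriction kills all such monomials. After negating some of the remaining variables, we have a refutation of $F_k$ to which the argument for \eqref{eq:lower} applies, with each $u$ now a product of literals. This gives $b2^b\ge2^{2^{k-1}}$, a contradiction for large $k$. The same proof allows separate variables for negated literals.
\end{proof}

\subsection{All Non-Taylor Languages}

The reduction is the usual one from the algebraic theory of constraint satisfaction. Its effect on proof degree was studied in \cite{AO19}.

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Take $D_0,D_1$ from Fact~\ref{fact:hard}. Introduce a variable $X_j$ for each variable $z_j$ of $F_k$, and a variable $Y_c$ for each $c\in D$. For each clause, write down the conjunction that defines its lifted relation, using fresh quantified variables. Merge variables joined by equalities, and replace any variable constrained to $\{c\}$ by $Y_c$. No coordinate of the lifted relation is constant and no two are always equal, so these steps do not affect the $X_j$. The result is an instance of $\Gamma$ with $n=\Theta(k^5)$ variables. Let $\chi$ be the indicator that $Y_c=c$ for all $c$, and let $r=-\chi$.

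Let $\beta$ be the univariate polynomial that is $1$ on $D_1$ and $0$ on $D\setminus D_1$. Substitute $z_j=\beta(X_j)$ into the refutation of $F_k$ and multiply by $\chi^2$. The left side becomes $-\chi$ on $D^n$, and the Boolean axioms vanish on $D^n$. Each clause polynomial times $\chi$ depends on $O(1)$ variables and vanishes whenever the constraints for that clause hold. It therefore has a derivation of degree $O(1)$. So $r$ has a proof of degree $O(1)$.

For the lower bound, fix $c_0\in D_0$ and $c_1\in D_1$. Map a Boolean assignment $z$ to the assignment with $X_j=c_{z_j}$ and $Y_c=c$. Give the quantified variables of each clause values that depend only on its three bits and that satisfy the conjunction whenever the clause holds. Every new variable depends on at most three bits. So $\mu$ pushes forward to a pseudo-distribution $\mu'$ of level $\lfloor k/3\rfloor$. It has $\mu'(\chi)=1$, and it violates each constraint with probability at most $2^{-2^{k-1}}$.

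Apply $\mu'$ to a proof of $r+\frac12\ge0$ of degree at most $k/4$. Monomials of this degree are bounded by $2^{O(k)}$ on $D^n$. As in \eqref{eq:lower}, we obtain $\frac12\le2^{O(k)}2^{-2^{k-1}}\sum_p\|\lambda_p\|$. The sum involves $2^{\poly(k)}$ coefficients, and the theorem follows.
\end{proof}

\section{Taylor Constraints}\label{sec:taylor}

It remains to prove Theorem~\ref{thm:taylor} and Corollary~\ref{cor:imp}. By Fact~\ref{fact:cyclic}, we may work with an idempotent cyclic operation $t$ of prime arity $\pi\le2|D|$.

Fix $m\ge1$, and let $N=n^{O(m)}$ be the number of partial assignments of size at most $2m$. Identify a linear functional $\varphi$ on $V_{2m}$ with the vector $(\varphi(\one_a))_a\in\R^N$. The vectors that arise are exactly those satisfying the marginalization equations, whose coefficients are $0$ and $\pm1$. Indeed, these equations express every coordinate through the assignments that avoid one fixed value of $D$, and the indicators of those assignments form a basis of $V_{2m}$. The \emph{$I$-marginal} of $\varphi$ is $(\varphi(\one_a))_{a\in D^I}$. Let $\|\varphi\|$ be the largest $\ell_1$ norm of a marginal.

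We let $t$ act on functionals as it acts on independent samples (compare \cite{BR16}):
\[
t(\varphi_1,\dots,\varphi_\pi)(f)=(\varphi_1\otimes\dots\otimes\varphi_\pi)(f\circ t).
\]
In coordinates, for $a\in D^I$,
\begin{equation}\label{eq:action}
t(\varphi_1,\dots,\varphi_\pi)(\one_a)=\sum_{\substack{a_1,\dots,a_\pi\in D^I\\ t(a_1,\dots,a_\pi)=a}}\ \prod_{j=1}^\pi\varphi_j(\one_{a_j}).
\end{equation}
This action is multilinear, and $\|t(\varphi_1,\dots,\varphi_\pi)\|\le\prod_j\|\varphi_j\|$. The $I$-marginal of the result depends only on the $I$-marginals of the arguments. The action also preserves pseudo-distributions of each level $k$. This is because $f\circ t\in V_k^{\otimes\pi}$ for $f\in V_k$, and a tensor product of positive semidefinite forms is positive semidefinite.

\subsection{A Chinese Remainder Theorem}

\begin{lemma}\label{lem:frobenius}
Let $U\subseteq\R^N$ be a space of functionals that is defined by equations with coefficients $0,\pm1$ and is closed under $t$. Every $\varphi\in U$ can be written as $\sum_s\gamma_s\,t(h_s,\dots,h_s)$ with
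\[
h_s\in U,\qquad\|h_s\|\le C,\qquad\sum_s|\gamma_s|\le C\|\varphi\|,
\]
where $C=2^{\poly(N)}$ does not depend on $U$.
\end{lemma}
\begin{proof}
Let $U_\Z=U\cap\Z^N$ and $h\in U_\Z$. Put $\varphi_1=\dots=\varphi_\pi=h$ in \eqref{eq:action}. Since $\pi$ is prime, the non-constant tuples $(a_1,\dots,a_\pi)$ fall into orbits of size $\pi$ under cyclic shifts. Since $t$ is cyclic, each orbit contributes a multiple of $\pi$. Since $t$ is idempotent, the only constant tuple in the sum contributes $h(\one_a)^\pi\equiv h(\one_a)\pmod\pi$. Hence
\[
t(h,\dots,h)-h\ \in\ U\cap\pi\Z^N=\pi U_\Z .
\]

By Lemma~\ref{lem:cramer}, $U$ has a basis of integer vectors of norm $2^{\poly(N)}$. Every element of $U_\Z$ is an integer combination of this basis plus a point of $U_\Z$ in the parallelepiped that the basis spans. So $U_\Z$ is generated by vectors $h$ of norm $2^{\poly(N)}$.

For these generators, the vectors $t(h,\dots,h)$ span $U_\Z/\pi U_\Z$, whose dimension over $\mathbb F_\pi$ is $\dim U$. Thus they generate a subgroup of full rank, and they span $U$ over $\R$. They are integer vectors of norm $2^{\poly(N)}$, so Lemma~\ref{lem:cramer} bounds the coefficients $\gamma_s$.
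\end{proof}

Suppose that for each $|I|\le2m$ we are given a set $R_I\subseteq D^I$ that $t$ preserves. Let $R$ be their union, and let
\[
A=\{\varphi:\varphi(\one_b)=0\text{ for all }b\notin R\text{ of size at most }2m\}.
\]
By \eqref{eq:action}, $A$ is closed under $t$.

A \emph{term} $T$ is a tree of applications of $t$ whose leaves are labeled by elements of $R$. Given functionals $(\psi_a)_{a\in R}$, we write $T(\psi)$ for its value. An \emph{expression} is a linear combination $\sum_jc_jT_j(\psi)$, and its \emph{weight} is $\sum_j|c_j|$. The next lemma is a quantitative linear analogue of the Baker--Pixley theorem \cite{BP75}.

\begin{lemma}\label{lem:crt}
Suppose that for each $I$ and $a\in R_I$ there is a $\psi_a\in A$ with $\|\psi_a\|\le2$ whose $I$-marginal is the point mass at $a$. Then every $\varphi\in A$ agrees on $V_m$ with an expression of weight at most $2^{\poly(N)}\|\varphi\|$ whose terms have at most $\pi N$ leaves each.
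\end{lemma}
\begin{proof}
List the sets of at most $m$ variables as $I_1,I_2,\dots$; there are at most $N$ of them. Let $U_j$ be the space of $\varphi\in A$ whose $I_i$-marginal is zero for all $i<j$. It satisfies the hypotheses of Lemma~\ref{lem:frobenius}. We prove the following claim by induction on $\ell$.

\begin{quote}
Let $\varphi\in U_j$ and $J\subseteq[j-1]$ with $|J|\le\pi^\ell$. There is an expression of depth $\ell$ and weight at most $w_\ell\|\varphi\|$ that has the same $I_j$-marginal as $\varphi$ and has zero $I_i$-marginal for all $i\in J$. Here $w_0=1$ and $w_{\ell+1}=C(Cw_\ell)^\pi$.
\end{quote}

For $\ell=0$, let $I=I_j\cup\bigcup_{i\in J}I_i$, so that $|I|\le2m$. The expression $\sum_{a\in R_I}\varphi(\one_a)\psi_a$ has the same $I$-marginal as $\varphi$, and its weight is at most $\|\varphi\|$.

For the step from $\ell$ to $\ell+1$, split $J$ into parts $J_1,\dots,J_\pi$ of size at most $\pi^\ell$. Write $\varphi=\sum_s\gamma_s\,t(h_s,\dots,h_s)$ by Lemma~\ref{lem:frobenius}. Let $\xi_{s,u}$ be the expression that the claim gives for $h_s$ and $J_u$, and take
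\[
\sum_s\gamma_s\,t(\xi_{s,1},\dots,\xi_{s,\pi}).
\]
Its $I_j$-marginal is that of $\varphi$. For $i\in J$, one argument of each summand has zero $I_i$-marginal, and so the summand has too. Expanding by multilinearity gives the weight bound and proves the claim.

Take the least $\ell$ with $\pi^\ell\ge N$, and take $J=[j-1]$. The terms then have at most $\pi N$ leaves, and $w:=w_\ell\le C^{3\pi N}$. Start from $\varphi_1=\varphi\in U_1=A$. Given $\varphi_j\in U_j$, subtract its expression to obtain $\varphi_{j+1}\in U_{j+1}$. Every term has norm at most $2^{\pi N}$, so $\|\varphi_{j+1}\|\le(1+2^{\pi N}w)\|\varphi_j\|$. After at most $N$ steps the remainder vanishes on $V_m$. The subtracted expressions have total weight at most $2^{\poly(N)}\|\varphi\|$.
\end{proof}

\begin{corollary}\label{cor:local}
Let $S\subseteq D^n$ be preserved by a Taylor operation. Every $f\in V_m$ that vanishes on $S$ is a linear combination of indicators of partial assignments of size at most $2m$ that do not extend to a point of $S$.
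\end{corollary}
\begin{proof}
Let $R_I$ be the projection of $S$ to $I$, and let $\psi_a$ be evaluation at a point of $S$ that extends $a$. Every term is then evaluation at a point of $S$. By Lemma~\ref{lem:crt}, every $\varphi\in A$ annihilates $f$. The annihilator of $A$ in $V_{2m}$ is spanned by the $\one_b$ with $b\notin R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:imp}]
Suppose that a Taylor operation preserves $\Gamma$. Being idempotent, it also preserves the singleton relations. Bulatov \cite{Bul17} and Zhuk \cite{Zhu20} proved that satisfiability is decidable in polynomial time for every finite language preserved by a Taylor operation. So we can list the partial assignments of size at most $2d$ that do not extend to a solution. By Corollary~\ref{cor:local}, the input vanishes on the solutions if and only if it lies in the span of their indicators. This is a linear system of polynomial size.

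Otherwise, apply the construction in the proof of Theorem~\ref{thm:converse} to an arbitrary 3-CNF. The polynomial $\chi$ has constant degree, and it vanishes on all solutions exactly when the formula is unsatisfiable. Membership in coNP is clear.
\end{proof}

\subsection{Constructing the Functional}

\begin{proof}[Proof of Theorem~\ref{thm:taylor}]
Let $m=2(d+\kappa)$. Call a bound \emph{small} if it is $2^{\poly(N,\log B)}$, for a polynomial that depends only on $D$ and $\kappa$. Let $G\ge2$ be a parameter. The bounds $C_1,\dots,C_4\ge1$ below are small and do not depend on $G$ or on the sets $R_I$. We fix $G$ in Step 3, in terms of these bounds.

\medskip\noindent\emph{Step 1: choosing the sets $R_I$.}
An assignment to the variables of a group is \emph{forbidden} if it violates that group. Let $Z$ be the sum of the indicators of the distinct forbidden assignments. For $a$ of size at most $2m$, put
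\[
\theta(a)=\inf\{\theta\ge0:\ \theta Z-\one_a\in\Sigma_{4m}\}\in[0,\infty].
\]
One of the $N+1$ intervals $(G^j,G^{j+1}]$, for $0\le j\le N$, contains none of these $N$ numbers. (Barto and Kozik \cite{BK16} choose thresholds in a similar way.) Let $\theta_0=G^j$. Call $a$ \emph{light} if $\theta(a)\le\theta_0$, and \emph{heavy} otherwise. Since $\Sigma_{4m}$ is closed and contains $Z$,
\begin{equation}\label{eq:light}
\theta_0Z-\one_b\in\Sigma_{4m}\qquad\text{for every light }b .
\end{equation}

Let $R_I$ be the closure under $t$ of the heavy elements of $D^I$, and define $A$ as above. Every $b\notin R$ is light. An extension $b$ of a forbidden assignment has $\theta(b)\le1$, so it is light. Hence the heavy elements of $D^I$ satisfy every group whose variables lie in $I$. Since $t$ preserves the groups, so do all elements of $R_I$. In other words,
\begin{equation}\label{eq:forbidden}
\text{no element of $R$ extends a forbidden assignment.}
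\end{equation}

\medskip\noindent\emph{Step 2: the generators.}
Let $a\in D^I$ be heavy. Then $\theta_0GZ-\one_a\notin\Sigma_{4m}$, so some pseudo-distribution $\nu$ of level $4m$ has $\nu(\one_a)>\theta_0G\,\nu(Z)\ge0$. Define $\mu_a(f)=\nu(\one_af)/\nu(\one_a)$. This is a pseudo-distribution of level $2m$, and its $I$-marginal is the point mass at $a$. For light $b$, \eqref{eq:light} gives
\[
\mu_a(\one_b)\le\frac{\nu(\one_b)}{\nu(\one_a)}\le\frac{\theta_0\,\nu(Z)}{\nu(\one_a)}\le\frac1G .
\]

The \emph{leak} of a pseudo-distribution is the largest probability that one of its marginals on at most $2m$ variables falls outside $R$. So $\mu_a$ has leak at most $N/G$. By \eqref{eq:action} and a union bound, the leak of $t(\mu_1,\dots,\mu_\pi)$ is at most the sum of the leaks of its arguments.

Every $a\in R_I$ is obtained from heavy elements in at most $N$ rounds of applying $t$. Apply $t$ to the corresponding pseudo-distributions in the same way. This gives, for every $a\in R_I$, a pseudo-distribution $\mu_a$ of level $2m$ whose $I$-marginal is the point mass at $a$ and whose leak is at most $\pi^NN/G$.

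Consider the equations saying that $\varphi\in A$ and that the $I$-marginal of $\varphi$ is supported on $\{a\}$. They have coefficients $0,\pm1$, and $\mu_a$ satisfies them up to its leak. By Lemma~\ref{lem:cramer}, there is an exact solution close to $\mu_a$. Rescale it to have value $1$ at $\one_a$. Once $G$ exceeds a small bound, this yields $\psi_a\in A$ whose $I$-marginal is the point mass at $a$, with
\[
\|\psi_a-\mu_a\|\le C_1/G\le1 .
\]
Thus Lemma~\ref{lem:crt} applies. By multilinearity, every term $T$ with at most $\pi N$ leaves satisfies
\begin{equation}\label{eq:perturb}
\|T(\psi)-T(\mu)\|\le\zeta:=\pi N\,2^{\pi N}C_1/G .
\end{equation}
Here $T(\psi)$ lies in $A$, and $T(\mu)$ is a pseudo-distribution of level $2m$.

\medskip\noindent\emph{Step 3: the functional and its spectrum.}
By Lemma~\ref{lem:cramer}, $A$ has a basis $(\varphi_i)$ of integer vectors of small norm. By Lemma~\ref{lem:crt}, we have $\varphi_i=\sum_jc_{ij}T_{ij}(\psi)$ on $V_m$, with $\sum_{i,j}|c_{ij}|\le C_2$. Put
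\[
L=\sum_{i,j}|c_{ij}|\,T_{ij}(\psi)\in A,\qquad\qquad\bar\mu=\sum_{i,j}|c_{ij}|\,T_{ij}(\mu).
\]
Polynomials of degree $e\le2d+\kappa$ lie in $V_m$, so $L$ is defined on them. Since $\|L\|\le2^{\pi N}C_2$, condition (a) holds.

Fix $q\in\cQ\cup\{1\}$, and let $K_q=\bigcap_{\varphi\in A}\ker M_q(\varphi)$. Let $s\in\R[x]_d$ be orthogonal to $K_q$, with $\|s\|_2=1$. After multiplication by a small common denominator, the matrices $M_q(\varphi_i)$ have small integer entries. Apply Lemma~\ref{lem:cramer} to the matrix obtained by stacking them. It gives an index $i$ and a monomial $u$ of degree at most $d$ with
\[
|\varphi_i(qsu)|\ge1/C_3 .
\]

Let $q^+=\max(q,0)$, as a function on $D^n$. It differs from $q$ only on forbidden assignments. So by \eqref{eq:forbidden}, $\varphi(qff')=\varphi(q^+ff')$ for all $\varphi\in A$ and $f,f'\in\R[x]_d$. Since $q^+$ is a non-negative combination of indicators of size at most $\kappa$, each $T_{ij}(\mu)$ makes $(f,f')\mapsto T_{ij}(\mu)(q^+ff')$ a positive semidefinite form on $\R[x]_d$.

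Choose $C_4$ so that $|\varphi(q^+ff')|\le C_4\|\varphi\|\,\|f\|_2\|f'\|_2$ for all $\varphi$, $q$, $f$ and $f'$. By \eqref{eq:perturb} and two applications of Cauchy--Schwarz,
\[
\frac1{C_3}\le\sum_j|c_{ij}|\,\big|T_{ij}(\mu)(q^+su)\big|+C_2C_4\zeta\le\sqrt{C_2C_4\,\bar\mu(q^+s^2)}+C_2C_4\zeta .
\]
Let $\delta=1/(8C_2C_3^2C_4)$. Now fix a small $G$ that is large enough for Step 2 and makes $C_2C_4\zeta\le\delta$. The last display gives $\bar\mu(q^+s^2)\ge2\delta$. Using \eqref{eq:perturb} again,
\[
L(qs^2)=L(q^+s^2)\ge\bar\mu(q^+s^2)-C_2C_4\zeta\ge\delta .
\]
Since $L\in A$, the symmetric matrix $M_q(L)$ annihilates $K_q$. It is therefore positive semidefinite, its kernel is exactly $K_q$, and its non-zero eigenvalues are at least $\delta$. This proves (b).

\medskip\noindent\emph{Step 4: the subspace.}
Let $W$ consist of the $w\in\R[x]_e$ with $\varphi(w)=0$ for all $\varphi\in A$. Then $W\subseteq\ker L$. By the definition of $K_q$, the space $W$ contains $qsf$ for all $s\in K_q$ and $f\in\R[x]_d$. If $p\in\cP$ and $\lambda p$ has degree at most $d$, then $\lambda p$ is a combination of indicators of extensions of forbidden assignments, each of size at most $d+\kappa$. So $\lambda p\in W$ by \eqref{eq:forbidden}. This proves (c).

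For (d), let $w\in W$. As a function on $D^n$, we can write $w=\sum_{b\notin R}\gamma_b\one_b$. Apply Lemma~\ref{lem:cramer} to the $0/1$ matrix of values of the $\one_b$. It lets us take $\gamma:=\sum_b|\gamma_b|$ to be at most a small multiple of $\|w\|$. Each $\one_b$ is a square, and each $b\notin R$ is light. So \eqref{eq:light} gives
\[
w+\gamma\theta_0Z=\sum_lh_l^2\quad\text{on }D^n,\qquad h_l\in V_{4m},
\]
with at most $\dim V_{4m}$ squares. Since $\theta_0\le G^N$ is small, each $h_l^2$ is bounded on $D^n$ by a small multiple of $\|w\|$. By Lemma~\ref{lem:cramer} again, each $h_l$ is a polynomial of degree $O(d)$ with $\|h_l\|_2^2$ at most a small multiple of $\|w\|$.

It remains to prove $-Z\ge0$. If the forbidden assignment $a$ violates an equation $p=0$, then $-\one_a=-(\one_a/p(a))\cdot p$ on $D^n$. If it violates an inequality $q\ge0$, then $-\one_a=(\one_a^2/|q(a)|)\cdot q$ on $D^n$. The constraints have integer coefficients and degree at most $\kappa$, so these denominators are bounded below by a positive constant.

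Multiply these identities by $\gamma\theta_0$ and add them to $\sum_lh_l^2$. The result equals $w$ on $D^n$. The difference is a polynomial of degree $O(d)$ whose norm is at most a small multiple of $\|w\|$, and we derive it from the domain polynomials by division. This gives a proof of $w\ge0$ of degree $O(d)$ whose magnitude is at most a small multiple of $\|w\|$. So (d) holds. As $N=n^{O(d)}$, the theorem follows.
\end{proof}

\end{document}
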